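\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\renewcommand{\Cap}{\operatorname{Cap}}

\allowdisplaybreaks
\title[Sharp connectivity criteria for spanning forests]
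{Flow Decomposition and Sharp Connectivity Criteria for Uniform Spanning
Forests on Unimodular Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the wired uniform spanning forest of a unimodular random network
is a single tree whenever $\sum_n n^3/\mu(B(o,n))=\infty$, provided that the
total conductance $\mu(o)$ at the root is integrable.  This settles the case
of critical volume growth $O(n^4)$, left open by Halberstam and Hutchcroft.
Examples of bounded degree show that the test is sharp for every regular
growth function.  When $\mu(o)$ is square integrable, we obtain an exact
criterion: the forest is connected if and only if the quenched return
probabilities satisfy $\sum_n nP^n(o,o)=\infty$.  We deduce that connectivity
passes to unimodular subnetworks, although it does not pass to arbitrary
subgraphs.  The same volume test implies that critical branching random walk
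conditioned to survive is recurrent, and this holds on every network, with no
invariance assumption.  The volume enters through a decomposition into paths
of the current of an arbitrarily stopped random walk.  No estimate for the
heat kernel or for the displacement of the walk is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The connectivity problem for uniform spanning forests asks when the
infinite-volume limit of uniform spanning trees is still a tree.  Pemantle
\cite{Pemantle91} constructed the limit on $\Z^d$ and showed that it is
connected for $d\le4$ and has infinitely many components for $d\ge5$.
Benjamini, Lyons, Peres and Schramm \cite{BLPS01,LPS03} reduced the question
for the wired forest of a general network to one about intersections of two
random walks.  On a vertex-transitive graph, their results show that
connectivity is equivalent to each of the conditions
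\begin{equation}\label{eq:transitive}
        \sum_{n=1}^\infty nP^n(o,o)=\infty,
        \qquad\qquad
        |B(o,n)|=O(n^4),
\end{equation}
where $P$ is the transition matrix of the walk and $B(o,n)$ is the
graph-distance ball.

Without symmetry, neither condition is sufficient.  The subgraph of $\Z^3$
formed by two half-spaces joined by one edge satisfies both, and its wired
forest is disconnected.  In particular, connectivity has no Rayleigh
monotonicity principle on general graphs.  It is therefore natural to turn to
unimodular random networks \cite{AL07}, which are homogeneous only in law.
They include clusters of invariant percolations on groups, stationary random
conductances, and local limits of finite graphs.

In their work on the arboreal gas, Halberstam and Hutchcroft \cite{HH24}
proved connectivity for unimodular random subgraphs of $\Z^d$, $d\le4$.  Their
proof uses a diffusive bound on the Euclidean displacement of the walk.  For
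abstract unimodular graphs their approach reaches volume growth $O(n^d)$ with
$d<4$, and they left the critical growth $O(n^4)$ open.  The difficulty is that
each dyadic scale then contributes only a bounded number of expected
intersections, so that a logarithmic loss in the displacement bound matters,
while a bound without loss is available only along a sequence of times
\cite{GLP17}.

In this paper we show that both conditions in \eqref{eq:transitive} imply
connectivity on unimodular networks.  The first remains an exact criterion.
The second can be relaxed to the integral test
\[
        \int_1^\infty\frac{r^3}{M_o(r)}\dd r=\infty,
\]
where $M_o(r)$ is the weighted volume of a ball, and this test is optimal.
We avoid displacement bounds by using the flow-decomposition method that Gu,
Hao, Huang and Sun developed for the Lane--Emden and Fujita problems
\cite{GHHS26a,GHHS26b}.

By a network $(V,\mu)$ we mean an infinite, connected, locally finite graph
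without loops, with conductances $\mu_{xy}=\mu_{yx}$ that are positive exactly
on the edges.  Put
\[
        \mu(x):=\sum_y\mu_{xy},
        \qquad
        P(x,y):=\frac{\mu_{xy}}{\mu(x)},
        \qquad
        g(x,y):=\frac1{\mu(y)}\sum_{n=0}^\infty P^n(x,y).
\]
The Green kernel $g$ is symmetric, and $g\equiv\infty$ if the network is
recurrent.  We write $\bP_x$ and $\bE_x$ for the law and expectation of the
walk $(X_n)$ started at $x$.  The quadratic Green energy is
\begin{equation}\label{eq:bubble}
        \cB(o):=\sum_{x\in V}g(o,x)^2\mu(x)
        =\frac1{\mu(o)}\sum_{n=0}^\infty(n+1)P^n(o,o).
\end{equation}
Since $g(x,\cdot)\ge P^n(x,y)g(y,\cdot)$, the convergence of a weighted sum
of $g(o,\cdot)^2$ does not depend on $o$.

Our metric conventions are those of \cite{GHHS26b}.  Given
$\nu:V\to(0,\infty)$, a positive symmetric edge length $\rho$ is
$\nu$-adapted if
\begin{equation}\label{eq:adapted}
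        \sum_{y\sim x}\mu_{xy}\rho(x,y)^2\le\nu(x),
        \qquad x\in V.
\end{equation}
Whenever such a pair appears, we assume that the closed balls $B_\rho(o,r)$ of
the path metric $d_\rho$ are finite, and we set
$M_o(r):=\nu(B_\rho(o,r))$.  The basic choice is $\nu=\mu$ and $\rho\equiv1$,
which gives the graph distance.  Let $\ell_0(V)$ be the space of finitely
supported functions, and for finite $A\subset V$ let
\[
 \cE(f):=\frac12\sum_{x,y}\mu_{xy}\bigl(f(x)-f(y)\bigr)^2,
 \qquad
 \Cap(A):=\inf\{\cE(f):f\in\ell_0(V),\ f=1\text{ on }A\}.
\]
Positive constants depending only on $q$ are denoted by $c_q$.  The symbols
$\lesssim$ and $\asymp$ stand for one-sided and two-sided bounds up to
constant factors.

Stopping times may be infinite and may use additional independent randomness.
For a stopping time $\zeta$ of the walk started at $o$, define the occupation
density
\begin{equation}\label{eq:occupation}
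        u_\zeta(x):=\frac1{\mu(x)}\,\bE_o\sum_{0\le n<\zeta}\1_{\{X_n=x\}}.
\end{equation}
Our basic estimate says that stopping the walk cannot make this density much
smaller than a capacity bound, unless the walk is stopped with probability
close to one.

\begin{theorem}\label{thm:occupation}
Let $q>1$, let $(V,\mu)$ be transient, and let $\rho$ be $\nu$-adapted.  For
every $o\in V$ and every stopping time $\zeta$,
\begin{align}
\sum_{x\in V}u_\zeta(x)^q\nu(x)
&\ge c_q\,\bP_o(\zeta=\infty)^q
 \int_0^\infty r\,\Cap\bigl(B_\rho(o,r)\bigr)^{1-q}\dd r
\label{eq:occupation-capacity}\\
&\ge c_q\,\bP_o(\zeta=\infty)^q
 \int_1^\infty\frac{r^{2q-1}}{M_o(r)^{q-1}}\dd r.
\label{eq:occupation-volume}
\end{align}
\end{theorem}

For $\zeta\equiv\infty$ one has $u_\zeta=g(o,\cdot)$, and
Theorem~\ref{thm:occupation} reduces to the Green-energy estimate of
\cite{GHHS26a}.

We apply it to two models.  The first is the \emph{wired forest}: the weak
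limit, along an exhaustion of $V$ by finite sets, of the random spanning trees
obtained by collapsing the complement to one vertex and weighting each tree by
the product of its conductances.  Two walks $X$ and $Y$ \emph{intersect
infinitely often} if $X_i=Y_j$ for infinitely many pairs $(i,j)$.  We use the
following facts from \cite[Theorems~9.2 and~9.4]{BLPS01}.
\begin{enumerate}[label=\textnormal{(F\arabic*)}]
\item If two independent walks with arbitrary starting points almost surely
intersect, then the wired forest is almost surely connected.
\item If two independent walks with arbitrary starting points almost surely
intersect only finitely often, then the wired forest almost surely has
infinitely many components.
\end{enumerate}

The second model is critical branching random walk conditioned to survive.
An offspring law $(\pi_k)_{k\ge0}$ is \emph{critical} if it has mean one and
$\pi_1<1$.  Kesten's tree \cite{Kesten86} has an infinite spine.  Each spine
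vertex has $k$ children with probability $k\pi_k$; one child continues the
spine, and the others are roots of independent Galton--Watson trees with law
$(\pi_k)$.  Place the root at $o$, and let each child make an independent
$P$-step from the position of its parent.  We call this process the
\emph{conditioned branching walk}.  It is \emph{recurrent} if it almost surely
visits $o$ infinitely often, and \emph{transient} if it almost surely visits
$o$ finitely often.

A random rooted network $(V,\mu,o)$, possibly carrying further marks, is
\emph{unimodular} if it satisfies the mass-transport principle
\begin{equation}\label{eq:mtp}
        \E\sum_{x\in V}F(o,x)=\E\sum_{x\in V}F(x,o)
\end{equation}
for all equivariant $F:V\times V\to[0,\infty]$.  Here a function, set or
kernel is \emph{equivariant} if it is obtained from the unrooted marked
network by a measurable rule that commutes with isomorphisms.  The symbols
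$\Prob$ and $\E$ refer to the law of the network.  Ergodicity is not assumed.

\begin{theorem}\label{thm:exact}
Let $(V,\mu,o)$ be unimodular with $\E\mu(o)<\infty$, and fix a critical
offspring law.  The following hold for almost every realization.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\cB(o)=\infty$, then two independent walks almost surely intersect
infinitely often, the wired forest is almost surely connected, and the
conditioned branching walk is recurrent.
\item If $\cB(o)<\infty$ and $\E\mu(o)^2<\infty$, then two independent walks
almost surely intersect only finitely often, and the wired forest almost
surely has infinitely many components.
\item If $\cB(o)<\infty$ and the offspring variance is finite, then the
conditioned branching walk is transient.
\end{enumerate}
\end{theorem}

Thus, under the two second-moment conditions, connectivity of the forest and
recurrence of the branching walk are both equivalent to
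$\sum_nnP^n(o,o)=\infty$.  Together with Theorem~\ref{thm:occupation}, this
leads to the volume criterion.

\begin{theorem}\label{thm:volume}
Let $(V,\mu,o)$ be unimodular, let $\nu$ be an equivariant vertex weight, and
let $\rho$ be an equivariant $\nu$-adapted length.  Suppose that
$\E[\mu(o)+\nu(o)]<\infty$.  Then, almost surely on the event
\begin{equation}\label{eq:volume-condition}
        \int_1^\infty\frac{r^3}{M_o(r)}\dd r=\infty,
\end{equation}
two independent walks intersect infinitely often and the wired forest is
connected.
\end{theorem}

Condition \eqref{eq:volume-condition} holds as soon as
$\liminf_{r\to\infty}r^{-4}M_o(r)<\infty$.  For graphs with unit conductances,
volume can also be measured by counting vertices.

\begin{corollary}\label{cor:counting}
Let $(G,o)$ be an infinite unimodular random graph with
$\E\deg(o)<\infty$.  Let $v$ be a positive nondecreasing function with
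\[
        \sum_{n=1}^\infty\frac{n^3}{v(n)}=\infty.
\]
If the random variables $|B(o,n)|/v(n)$, $n\ge1$, are tight, then the wired
forest of $G$ is almost surely connected.  In particular, this is so if
$|B(o,n)|=O(n^4)$ almost surely, or if $\E|B(o,n)|=O(n^4)$.
\end{corollary}

The exact criterion also restores Rayleigh monotonicity within the unimodular
class.

\begin{theorem}\label{thm:monotone}
Let $(V,\mu,o)$ be unimodular with $\E\mu(o)^2<\infty$, and suppose that its
wired forest is almost surely connected.  Let $\mu'$ be an equivariant,
locally finite, possibly disconnected system of conductances on $V$ whose
energy satisfies
\[
        \cE'(f)\le C\cE(f),\qquad f\in\ell_0(V),
\]
for a constant $C$.  Then, almost surely, every infinite component of
$(V,\mu')$ has a connected wired forest.
\end{theorem}

The hypothesis holds when $0\le\mu'\le C\mu$, and hence for every unimodular
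percolation.  For $(V,\mu)=\Z^d$ with $d\le4$, this gives back the theorem of
\cite{HH24} on translation-invariant subgraphs.

For the branching walk, the volume test needs no invariance at all.  Define
\begin{equation}\label{eq:Psi}
        \Psi(s):=\sum_{k\ge2}\pi_k\bigl((1-s)^k-1+ks\bigr),
        \qquad 0\le s\le1.
\end{equation}
The expression in parentheses increases with $k$ and equals $s^2$ for $k=2$.
Hence every critical law satisfies $\Psi(s)\gtrsim s^2$.  If
$\sum_{j\ge k}\pi_j\gtrsim k^{-q}$, then $\Psi(s)\gtrsim s^q$.

\begin{theorem}\label{thm:branching}
Let $(V,\mu)$ be any network, let $\nu=\mu$, and let $\rho$ be $\mu$-adapted.
Suppose that a critical offspring law satisfies $\Psi(s)\gtrsim s^q$ for some
$q\in(1,2]$.  If
\begin{equation}\label{eq:branching-condition}
        \int_1^\infty\frac{r^{2q-1}}{M_o(r)^{q-1}}\dd r=\infty,
\end{equation}
then the conditioned branching walk is recurrent.  In particular, it is
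recurrent on every infinite connected subgraph of $\Z^4$, for every critical
offspring law.
\end{theorem}

On the lattice we obtain both sides of the transition at dimension four,
without mixing assumptions.

\begin{corollary}\label{cor:lattice}
Let $(\mu_e)$ be stationary nonnegative conductances on the nearest-neighbor
edges of $\Z^d$, with $\E\mu_e<\infty$ for every edge $e$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $d\le4$, then almost surely, on every infinite cluster, the wired
forest is connected and every conditioned branching walk is recurrent.
\item If $d\ge5$ and $\E\mu_e^{-1}<\infty$ for every $e$, then almost surely
every conditioned branching walk with finite offspring variance is transient.
If also $\E\mu_e^2<\infty$ for every $e$, then the wired forest almost surely
has infinitely many components.
\end{enumerate}
\end{corollary}

Finally, condition \eqref{eq:volume-condition} cannot be weakened, even for
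graphs of bounded degree.

\begin{proposition}\label{prop:sharp}
Let $v:[1,\infty)\to(0,\infty)$ be such that $v(r)/r$ is nondecreasing,
$v(2r)\lesssim v(r)$, and
\[
        \int_1^\infty\frac{r^3}{v(r)}\dd r<\infty.
\]
There is a unimodular random graph of bounded degree with
$|B(x,r)|\lesssim v(r)$, uniformly in $x$ and $r\ge1$, on which the wired
forest has infinitely many components and every conditioned branching walk
with finite offspring variance is transient.
\end{proposition}

Several of our tools come from earlier work.  Last-intersection arguments are
classical on $\Z^d$; see \cite{Lawler91}.  They were combined with mass
transport for collisions in \cite{HP15} and for intersections in \cite{HH24},
and Lemma~\ref{lem:last} below is a reweighted form of the criterion in
\cite{HH24}.  The restart argument in Proposition~\ref{prop:restart} is
modeled on Khas'minskii's lemma \cite{Khas59}, and
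Lemma~\ref{lem:comparison} is a variant of the trace comparison in
\cite[Section~5]{AL07}.  For the branching walk on $\Z^d$ with geometric
offspring, Benjamini and Curien \cite{BC12} proved that recurrence holds
exactly when $d\le4$.  Legrand, Sabot and Schapira \cite{LSS24} extended this
to offspring laws with a third moment and to random environments in which
suitable quenched Green function estimates are available.  Section~3 adapts
the method of \cite{GHHS26a,GHHS26b}.  In \cite{GHHS26b}, the killing in the
resolvent equation is represented by additional edges, and the current is
decomposed into voltage-decreasing paths.  Here the killing comes from an
arbitrary stopping rule, and we retain only the paths that are never killed.

The argument has three parts.  If either the intersection property or
recurrence of the branching walk fails, we construct a stopping time that is
infinite with positive probability and has a square-summable occupation
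density.  On a unimodular network, restarting this rule on a set of good
vertices shows that the Green kernel itself is square summable.  On any
network, a Hardy inequality along the surviving paths of the current shows
that such a stopping time is incompatible with the volume condition.

Section~2 constructs the stopping times and contains the mass-transport
arguments.  Section~3 proves Theorem~\ref{thm:occupation}.  The connectivity
and recurrence criteria are deduced in Section~4, and Section~5 treats
stationary conductances and the sharpness examples.

\section{Stopping times, intersections, and mass transport}

Let the network be transient, let $\zeta$ be a stopping time for the walk
started at $o$, and put
\[
        \kappa(x):=\bP_o(\zeta<\infty,\ X_\zeta=x).
\]
The density $u_\zeta\le g(o,\cdot)$ is finite.  By the Markov property,
\[
 \sum_y\mu_{xy}u_\zeta(y)
 =\bE_o\sum_{0\le n<\zeta}\1_{\{X_{n+1}=x\}}
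 =\mu(x)u_\zeta(x)+\kappa(x)-\1_{\{o\}}(x).
\]
Thus $u_\zeta$ is a voltage with a unit source at $o$ and sinks $\kappa$:
\begin{equation}\label{eq:kirchhoff}
        \sum_y\mu_{xy}\bigl(u_\zeta(x)-u_\zeta(y)\bigr)+\kappa(x)
        =\1_{\{o\}}(x),
        \qquad x\in V.
\end{equation}

We shall use two immediate consequences of \eqref{eq:mtp}.  An equivariant
property that holds almost surely at the root holds almost surely at every
vertex.  Also, the component of the root in an equivariant system of
conductances, conditioned to be infinite, is again unimodular.

\subsection{Stopping times from intersections}

\begin{lemma}\label{lem:last}
Let $(V,\mu,o)$ be unimodular with $\E\mu(o)<\infty$.  Almost every transient
realization has the following property.  If two independent walks from $o$
intersect only finitely often with positive probability, then
\begin{equation}\label{eq:green-sum}
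        \bP_y\Bigl(\sum_{n\ge0}g(y,X_n)<\infty\Bigr)>0
\end{equation}
for some $y\in V$.
\end{lemma}

\begin{proof}
In this proof, under $\bP_x$, let $(X_i)_{i\in\Z}$ and $(Y_j)_{j\in\Z}$ be
two-sided walks whose four halves $X^\pm,Y^\pm$ are independent walks from
$x$.  Order
\[
        I:=\{(i,j)\in\Z^2:X_i=Y_j\}
\]
lexicographically, and let $L$ be the event that $(0,0)$ is the maximum of
$I$.  Define
\[
        F(x,y):=\mu(x)\,
        \bP_x\bigl(I\text{ has a maximum }(i,j),\text{ and }X_i=y\bigr).
\]
Then $\sum_yF(x,y)\le\mu(x)$.  By \eqref{eq:mtp}, almost surely
\begin{equation}\label{eq:received}
        \sum_xF(x,y)<\infty\qquad\text{for every }y\in V.
\end{equation}

By reversibility, the $\sigma$-finite measure
$\Lambda:=\sum_x\mu(x)\bP_x(X\in\cdot\,)$ is invariant under time shifts.
Shifting the two walks separately gives
\begin{align}
F(x,y)
&=\frac1{\mu(x)}\sum_{i,j}(\Lambda\otimes\Lambda)
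  \bigl(X_0=Y_0=x,\ X_i=Y_j=y,\ \max I=(i,j)\bigr)\notag\\
&=\frac{\mu(y)^2}{\mu(x)}\,
  \bE_y\bigl[\1_L\,\#\{(i,j):X_i=Y_j=x\}\bigr].
\label{eq:shifted}
\end{align}
Under $\bP_y$, the event $L$ says that $X_i\ne Y_j$ for $i>0$, $j\in\Z$, and
that $Y_j\ne y$ for $j>0$.  It does not involve $X^-$.  Keep only $i\le0$ and
$j\ge0$ in \eqref{eq:shifted}, sum over $x$, and integrate out $X^-$.  This
yields
\begin{equation}\label{eq:last-green}
        \sum_xF(x,y)
        \ge\mu(y)^2\,\bE_y\Bigl[\1_L\sum_{j\ge0}g(y,Y_j)\Bigr].
\end{equation}

Let $J$ be the indicator that two one-sided paths intersect only finitely
often, and suppose that $p:=\bE_oJ(X^+,Y^+)>0$.  Conditioning on $X^\pm$, and
then on $Y^+$, two applications of Jensen's inequality give
\[
 \bP_o(I\text{ is finite})
 \ge\bigl(\bE_o[J(X^+,Y^+)J(X^-,Y^+)]\bigr)^2\ge p^4.
\]
Hence $F(o,y)>0$ for some $y$, and $\bP_y(L)>0$ by \eqref{eq:shifted}.  By
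\eqref{eq:received} and \eqref{eq:last-green}, the sum
$\sum_{j\ge0}g(y,Y_j)$ is $\bP_y$-almost surely finite on $L$.
\end{proof}

\begin{lemma}\label{lem:green-stopping}
Let $(V,\mu)$ be transient.  For the walk started at $y$ and $K\ge1$, put
\[
        \zeta:=\inf\Bigl\{n\ge0:\sum_{j=0}^ng(y,X_j)>K\Bigr\}.
\]
Then $\sum_xu_\zeta(x)^2\mu(x)\le K$.  If \eqref{eq:green-sum} holds, then
$\bP_y(\zeta=\infty)>0$ for all large $K$.
\end{lemma}

\begin{proof}
Since $u_\zeta\le g(y,\cdot)$,
\[
        \sum_xu_\zeta(x)^2\mu(x)
        \le\sum_xg(y,x)u_\zeta(x)\mu(x)
        =\bE_y\sum_{n<\zeta}g(y,X_n)\le K.
\]
As $K\to\infty$, the events $\{\zeta=\infty\}$ increase to the event in
\eqref{eq:green-sum}.
\end{proof}

\subsection{Stopping times from branching walks}

Fix a critical offspring law.  The function $\Psi$ in \eqref{eq:Psi} is
increasing and convex, and
\[
 \Psi(s)=\sum_{k\ge0}\pi_k(1-s)^k-1+s,
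 \qquad
 \Psi'(s)=1-\sum_{k\ge1}k\pi_k(1-s)^{k-1}.
\]
In particular, $\Psi(0)=0$ and $\Psi(1)=\pi_0<1$.

Let $h(x)$ be the probability that the unconditioned branching walk, started
with one particle at $x$, ever visits $o$.  Then $h>0$ and $h(o)=1$.
Conditioning on the first generation, and bounding a probability by an
expected number of visits, we get
\begin{equation}\label{eq:hitting}
        h=Ph-\Psi(Ph)\quad\text{on }V\setminus\{o\},
        \qquad
        h(x)\le\sum_{n\ge0}P^n(x,o)=\mu(o)g(x,o).
\end{equation}

In the conditioned branching walk, the spine performs an ordinary walk
$(X_n)$.  Given this walk, the finite bushes attached to the spine vertices
are independent, and the $n$th bush visits $o$ with probability
$\Psi'(Ph(X_n))$.  Suppose that the network is transient.  By the
Borel--Cantelli lemmas, up to a null set,
\begin{equation}\label{eq:spine}
        \{o\text{ is visited finitely often}\}
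        =\Bigl\{\sum_{n\ge0}\Psi'\bigl(Ph(X_n)\bigr)<\infty\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:branching-stopping}
Let $(V,\mu)$ be transient, and put $w:=\Psi(Ph)/Ph$.  Start the walk at $o$.
At each time $n\ge1$, stop it if $X_n=o$, and otherwise stop it with
probability $w(X_n)$.  The resulting stopping time $\zeta$ has the following
properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\Psi(s)\gtrsim s^q$, then $\sum_xu_\zeta(x)^q\mu(x)<\infty$.
\item If the conditioned branching walk from $o$ is not recurrent, then
$\bP_o(\zeta=\infty)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convexity gives $w\le\pi_0$ and $w\le\Psi'(Ph)$.  Let $T$ be the hitting time
of $o$.  We iterate the identity $h=(1-w)Ph$, valid off $o$, up to time
$\min\{n,T\}$.  The event $\{T>n\}$ contributes at most $P^nh(x)$, which tends
to zero by \eqref{eq:hitting} and transience.  Therefore
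\[
        h(x)=\bE_x\Bigl[\1_{\{T<\infty\}}
        \prod_{0\le n<T}\bigl(1-w(X_n)\bigr)\Bigr].
\]
Reversing a path from $x$ to $o$ multiplies its probability by
$\mu(x)/\mu(o)$, and the product becomes the probability that the reversed
path is not stopped.  Hence $h=\mu(o)u_\zeta$.  Now \eqref{eq:kirchhoff} and
\eqref{eq:hitting} give $\mu(o)\kappa(x)=\mu(x)\Psi(Ph(x))$ for $x\ne o$.
Since $h\le Ph$ off $o$ and $\sum_x\kappa(x)\le1$,
\[
        \sum_{x\ne o}\Psi\bigl(h(x)\bigr)\mu(x)\le\mu(o).
\]
This proves (i).

Under the hypothesis of (ii), \eqref{eq:spine} shows that
$\sum_nw(X_n)<\infty$ with positive probability.  Decomposing at the last
visit to $o$, we see that with positive probability this sum is finite and the
walk never returns to $o$.  Given such a trajectory, the probability of never
stopping is $\prod_{n\ge1}(1-w(X_n))$.  It is positive because
$w\le\pi_0<1$.
\end{proof}

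\subsection{Reduction to the Green energy}

For the rest of this section, $(V,\mu,o)$ is unimodular and
$\E\mu(o)<\infty$.  We first show that square summability of $g$ may be tested
on any equivariant set, and then holds for every integrable weight.

\begin{lemma}\label{lem:weights}
Let $A\subset V$ be equivariant, and suppose that almost surely
$\sum_{y\in A}g(x,y)^2<\infty$ for all $x\in A$.  Let $\nu\ge0$ be equivariant
with $\E\nu(o)<\infty$.  Then
\begin{equation}\label{eq:weighted-energy}
        \sum_{x\in V}g(o,x)^2\nu(x)<\infty
\end{equation}
almost surely on $\{A\ne\emptyset\}$.  In particular,
\eqref{eq:weighted-energy} holds almost surely on $\{\cB(o)<\infty\}$.
\end{lemma}

\begin{proof}
For an integer $K\ge1$, let
\[
        A_K:=\Bigl\{x\in A:\sum_{y\in A}g(x,y)^2\le K\Bigr\}.
\]
Let $H(x,a)$ be the probability that the walk from $x$ visits $A_K$ and does
so for the first time at $a$, with time zero included.  The swept weight
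$\widehat\nu(a):=\sum_x\nu(x)H(x,a)$ is supported on $A_K$, and \eqref{eq:mtp}
gives $\E\widehat\nu(o)\le\E\nu(o)$.

If $o\in A_K$, then $g(x,o)=\sum_aH(x,a)g(a,o)$.  Since $\sum_aH(x,a)\le1$, it
follows that $g(x,o)^2\le\sum_aH(x,a)g(a,o)^2$.  A second use of
\eqref{eq:mtp} yields
\begin{align*}
\E\Bigl[\1_{A_K}(o)\sum_xg(o,x)^2\nu(x)\Bigr]
&\le\E\Bigl[\1_{A_K}(o)\sum_ag(o,a)^2\widehat\nu(a)\Bigr]\\
&=\E\Bigl[\widehat\nu(o)\sum_{x\in A_K}g(o,x)^2\Bigr]
\le K\,\E\nu(o).
\end{align*}
As $A=\bigcup_KA_K$, almost surely $\sum_xg(a,x)^2\nu(x)<\infty$ for every
$a\in A$.  Convergence is independent of the basepoint, which proves the first
assertion.  For the second, apply the first to the sets
$\{x:\cB(x)<\infty,\ \mu(x)\ge1/K\}$.
\end{proof}

\begin{proposition}\label{prop:restart}
On transient realizations, let a stopping time $\zeta_x$ be given for the walk
started at each vertex $x$, in such a way that $u_{\zeta_x}(y)$ and
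$\alpha(x):=\bP_x(\zeta_x=\infty)$ are equivariant.  Then $\cB(o)<\infty$
almost surely on the event that the network is transient and
\[
        \alpha(x)>0,
        \qquad
        \sum_yu_{\zeta_x}(y)^2\mu(y)<\infty
\]
for some $x\in V$.
\end{proposition}

\begin{proof}
For an integer $K\ge1$, set
\[
        A:=\bigl\{x:\alpha(x)\ge1/K,\ \
        \|u_{\zeta_x}\|_{\ell^2(V,\mu)}\le K,\ \ \mu(x)\ge1/K\bigr\},
\]
with $A=\emptyset$ on recurrent realizations.  Let $D\subset A$ be finite and
put
\[
        m:=\sup_{x\in V}\|g(x,\cdot)\|_{\ell^2(D,\mu)}.
\]
This is finite because $g(x,y)\le g(y,y)$.  A walk must enter $A$ in order to
visit $D$.  By the strong Markov property and Minkowski's inequality, the
supremum may therefore be restricted to $x\in A$.  For such $x$,
\[
        g(x,\cdot)=u_{\zeta_x}
        +\bE_x\bigl[\1_{\{\zeta_x<\infty\}}\,g(X_{\zeta_x},\cdot)\bigr].
\]
Taking norms gives $m\le K+(1-1/K)m$, that is, $m\le K^2$.  Letting
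$D\uparrow A$, we obtain $\sum_{y\in A}g(x,y)^2\le K^5$ for all $x\in A$.
Apply Lemma~\ref{lem:weights} with $\nu=\mu$, and take the union over $K$.
\end{proof}

\subsection{Comparison of Green kernels}

For a nonnegative kernel $S$ and a function $f\ge0$, write
$\langle f,Sf\rangle:=\sum_{x,y}f(x)S(x,y)f(y)$.  Then
\begin{equation}\label{eq:variational}
        \langle f,gf\rangle
        =\sup_{\phi\in\ell_0(V)}\Bigl(2\sum_xf(x)\phi(x)-\cE(\phi)\Bigr),
        \qquad 0\le f\in\ell_0(V).
\end{equation}
Indeed, the supremum over functions supported in a finite set $D$ is the
quadratic form of the Green kernel killed outside $D$, and these kernels
increase to $g$.  An inequality between energies thus compares Green kernels
as quadratic forms, though not pointwise.  Under unimodularity this is enough.

\begin{lemma}\label{lem:comparison}
Let $A\subset V$ and $\widetilde g:A\times A\to[0,\infty)$ be equivariant.
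Suppose that $\sum_{y\in A}\widetilde g(x,y)^2<\infty$ for all $x\in A$, and
that
\begin{equation}\label{eq:form-comparison}
        \langle f,gf\rangle\le\langle f,\widetilde gf\rangle,
        \qquad 0\le f\in\ell_0(A).
\end{equation}
Then $\cB(o)<\infty$ almost surely on $\{A\ne\emptyset\}$.
\end{lemma}

\begin{proof}
Writing $A$ as an increasing union of equivariant subsets, we may assume that
$\sum_{y\in A}\widetilde g(x,y)^2\le K$ and $\mu(x)\ge1/K$ for all $x\in A$,
where $K$ is a constant.  By monotone convergence,
\eqref{eq:form-comparison} holds for every $f\ge0$ supported in $A$.  For
nonnegative equivariant kernels, put
\[
        [S,T]:=\E\Bigl[\1_A(o)\sum_{y\in A}S(o,y)T(o,y)\Bigr].
\]
The heat kernel $p_s(x,y):=e^{s(P-I)}(x,y)/\mu(y)$ satisfies
\[
        p_s(o,y)=\sum_zp_{s/2}(z,o)\,p_{s/2}(z,y)\,\mu(z).
\]
Interchanging $o$ and $z$ by \eqref{eq:mtp}, we find
\[
        [p_s,S]=\E\bigl[\mu(o)\langle f_s,Sf_s\rangle\bigr],
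        \qquad
        f_s:=\1_A\,p_{s/2}(o,\cdot).
\]
Hence $[p_s,g]\le[p_s,\widetilde g]$.  The kernels $g_t:=\int_0^tp_s\dd s$
increase pointwise to $g$, so the Cauchy--Schwarz inequality gives
\[
        [g_t,g_t]\le[g_t,g]\le[g_t,\widetilde g]
        \le K^{1/2}[g_t,g_t]^{1/2}.
\]
The left side is finite, since $\sum_{y\in A}g_t(o,y)\le Kt$.  It follows that
$[g_t,g_t]\le K$, and then $[g,g]\le K$.  Lemma~\ref{lem:weights} with
$\nu=\mu$ completes the proof.
\end{proof}

\section{Flow decomposition and occupation--capacity estimates}

In this section the network is deterministic and transient.  Fix $q>1$, a
$\nu$-adapted length $\rho$, and a stopping time $\zeta$ for the walk started
at $o$.  Write $u:=u_\zeta$ and $\alpha:=\bP_o(\zeta=\infty)$.

\subsection{The surviving part of the current}

The current generated by $u$ is
\[
        \theta_{xy}:=\mu_{xy}\bigl(u(x)-u(y)\bigr)_+.
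\]
We regard $\kappa(x)$ as the current through a killing edge at $x$.  Equation
\eqref{eq:kirchhoff} then states that inflow equals outflow:
\begin{equation}\label{eq:throughput}
        t(x):=\1_{\{o\}}(x)+\sum_y\theta_{yx}
        =\kappa(x)+\sum_y\theta_{xy}.
\end{equation}
The next lemma uses the standard construction of a random path from an acyclic
flow; compare \cite[Section~3.1]{LP16}.

\begin{lemma}\label{lem:paths}
There is a measure $\Q$, of total mass between $\alpha$ and $1$, on infinite
paths $\gamma=(x_0=o,x_1,\ldots)$ along which $u$ strictly decreases, such that
\begin{equation}\label{eq:usage}
        \Q\bigl(\gamma\text{ uses }(x,y)\bigr)\le\theta_{xy}
        \qquad\text{for every directed edge }(x,y).
\end{equation}
\end{lemma}

\begin{proof}
Run a Markov chain from $o$ which, at $x$, moves to $y$ with probability
$\theta_{xy}/t(x)$ and is killed with probability $\kappa(x)/t(x)$.  By
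\eqref{eq:throughput}, these probabilities sum to one, and $t>0$ at every
vertex that the chain can reach.  Let $t_n(x)$ be the expected number of
visits to $x$ up to time $n$.  Then $t_0=\1_{\{o\}}$ and
\[
        t_{n+1}(x)=\1_{\{o\}}(x)
        +\sum_{y:\,t(y)>0}\frac{t_n(y)}{t(y)}\,\theta_{yx}.
\]
Induction gives $t_n\le t$.  Thus the chain uses $(x,y)$ with probability at
most $\theta_{xy}$, and it is killed with probability at most
$\sum_x\kappa(x)=1-\alpha$.  Let $\Q$ be its law restricted to the event that
it is never killed.
\end{proof}

These paths are self-avoiding, so they eventually leave every finite set for
good.  Along such a path, write
\[
        u_i:=u(x_i)>0,
        \qquad
        \delta_i:=u_i-u_{i+1}>0,
        \qquad
        \ell_i:=\rho(x_i,x_{i+1}).
\]
Following \cite{GHHS26b}, we consider the path energy
\[
        H_\gamma:=\sum_{i\ge0}\frac{\ell_i^2u_i^q}{\delta_i}.
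\]
When $H_\gamma$ is integrated, the voltage drop in the denominator cancels the
one in $\theta_{xy}$.  Thus \eqref{eq:usage} and \eqref{eq:adapted} give
\begin{equation}\label{eq:mean-path-energy}
        \int H_\gamma\dd\Q
        \le\sum_xu(x)^q\sum_{y\sim x}\mu_{xy}\rho(x,y)^2
        \le\sum_xu(x)^q\nu(x).
\end{equation}

\subsection{A Hardy inequality along surviving paths}

For $r>0$, let $i(r)$ be the first index $i$ with
$x_{i+1}\notin B_\rho(o,r)$, and put $Z_r(\gamma):=u_{i(r)}$.

\begin{lemma}\label{lem:hardy}
For every path as above,
\[
        H_\gamma\ge c_q\int_0^\infty r\,Z_r(\gamma)^{q-1}\dd r.
\]
\end{lemma}

\begin{proof}
For $k\in\Z$, set
\[
        I_k:=\{i:2^{-k-1}<u_i\le2^{-k}\},
        \qquad
        L_k:=\sum_{i\in I_k}\ell_i,
        \qquad
        R_k:=\sum_{j\le k}L_j.
\]
The drops $\delta_i$, $i\in I_k$, sum to at most $2^{-k}$.  By the
Cauchy--Schwarz inequality,
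\[
        L_k^2\le2^{-k}\sum_{i\in I_k}\frac{\ell_i^2}{\delta_i}
        \le2^q\,2^{k(q-1)}\sum_{i\in I_k}\frac{\ell_i^2u_i^q}{\delta_i}.
\]
Let $a:=2^{-(q-1)/2}<1$.  Since $a^kR_k=\sum_{j\le k}a^{k-j}a^jL_j$, Young's
convolution inequality yields
\[
        \sum_ka^{2k}R_k^2
        \le\frac1{(1-a)^2}\sum_ka^{2k}L_k^2
        \le\frac{2^q}{(1-a)^2}\,H_\gamma.
\]
Suppose that $i(r)\in I_k$.  Then $Z_r^{q-1}\le a^{2k}$.  Moreover, all
indices up to $i(r)$ belong to $\bigcup_{j\le k}I_j$, so that
$r<d_\rho(o,x_{i(r)+1})\le R_k$.  Splitting the integral according to $k$
gives
\[
        \int_0^\infty rZ_r^{q-1}\dd r\le\frac12\sum_ka^{2k}R_k^2,
\]
and the lemma follows.
\end{proof}

\subsection{Exit voltages and capacities}

The following is the counterpart of the stopped-flow estimate in
\cite{GHHS26b}.

\begin{lemma}\label{lem:exit}
For every $r>0$,
\[
        \int Z_r^{q-1}\dd\Q
        \ge\alpha^q\,\Cap\bigl(B_\rho(o,r)\bigr)^{1-q}.
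\]
\end{lemma}

\begin{proof}
Let $f\in\ell_0(V)$ equal $1$ on $B_\rho(o,r)$.  Then $f(x_{i(r)})=1$, and
$f(x_i)=0$ for all large $i$.  Since $\sum_{i\ge i(r)}\delta_i\le Z_r$,
\[
        1\le\Bigl(\sum_{i\ge i(r)}|f(x_i)-f(x_{i+1})|\Bigr)^2
        \le Z_r\sum_{i\ge0}\frac{(f(x_i)-f(x_{i+1}))^2}{\delta_i}.
\]
Divide by $Z_r$ and integrate.  Each edge carries current in at most one
direction, so \eqref{eq:usage} gives $\int Z_r^{-1}\dd\Q\le\cE(f)$.  Hence
$\int Z_r^{-1}\dd\Q\le\Cap(B_\rho(o,r))$.  It remains to use H\"older's
inequality in the form
\[
        \alpha\le\Bigl(\int Z_r^{q-1}\dd\Q\Bigr)^{1/q}
        \Bigl(\int Z_r^{-1}\dd\Q\Bigr)^{(q-1)/q}.
        \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:occupation}]
Integrate Lemma~\ref{lem:hardy} with respect to $\Q$, and apply
\eqref{eq:mean-path-energy}, Tonelli's theorem and Lemma~\ref{lem:exit}.  This
proves \eqref{eq:occupation-capacity}.  The cutoff
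$f:=\min\{1,(2-d_\rho(o,\cdot)/r)_+\}$ changes by at most $\rho(x,y)/r$ across
an edge $\{x,y\}$, and does not change unless one endpoint lies in
$B_\rho(o,2r)$.  By \eqref{eq:adapted},
\[
        \Cap\bigl(B_\rho(o,r)\bigr)\le\cE(f)\le r^{-2}M_o(2r).
\]
Inserting this bound and substituting $s=2r$ gives
\eqref{eq:occupation-volume}.
\end{proof}

\section{Proofs of the connectivity and recurrence criteria}

On a recurrent network, each walk visits every vertex infinitely often.  The
intersection property, connectivity of the forest, and recurrence of the
branching walk are then automatic.  In proving these properties we may
therefore assume transience.

\subsection{Proof of the exact criterion}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Consider the event that two independent walks from $o$ intersect only finitely
often with positive probability.  By Lemmas~\ref{lem:last}
and~\ref{lem:green-stopping}, almost surely on this event there are an integer
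$K$ and a vertex $y$ for which the stopping time of
Lemma~\ref{lem:green-stopping} is infinite with positive probability and has
occupation density in $\ell^2(V,\mu)$.  For each fixed $K$ these stopping
times form an equivariant family, so Proposition~\ref{prop:restart} gives
$\cB(o)<\infty$.

Thus, almost surely on $\{\cB(o)=\infty\}$, two walks from $o$ intersect
infinitely often with probability one.  The same holds for any starting points
$x$ and $y$: condition the walks to begin with fixed paths from $o$ to $x$ and
to $y$, and note that by transience these initial paths account for finitely
many intersections.  Connectivity follows from (F1).

Similarly, suppose that the conditioned branching walk is not recurrent.  The
stopping times of Lemma~\ref{lem:branching-stopping}, constructed at every
starting vertex, form an equivariant family.  That lemma with $q=2$ and
Proposition~\ref{prop:restart} again give $\cB(o)<\infty$ almost surely.  This
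proves (i).

For (ii), Lemma~\ref{lem:weights} with $\nu(x)=\mu(x)^2$ shows that
$\sum_zg(x,z)^2\mu(z)^2<\infty$ for all $x$.  The expected number of
intersections of independent walks from $x$ and $y$ is
\[
        \sum_zg(x,z)g(y,z)\mu(z)^2,
\]
which is finite by the Cauchy--Schwarz inequality.  Now apply (F2).

For (iii), let $\sigma^2=\sum_kk(k-1)\pi_k$ be the offspring variance.  Then
$\Psi'(s)\le\sigma^2s$, and \eqref{eq:hitting} gives
$Ph\le\mu(o)g(\cdot,o)$.  Therefore
\[
        \bE_o\sum_{n\ge0}\Psi'\bigl(Ph(X_n)\bigr)
        \le\sigma^2\mu(o)\,\cB(o)<\infty,
\]
and transience follows from \eqref{eq:spine}.
\end{proof}

\subsection{Proof of the volume criterion for forests}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
On the event \eqref{eq:volume-condition}, Theorem~\ref{thm:occupation} with
$q=2$ and $\zeta\equiv\infty$ gives $\sum_xg(o,x)^2\nu(x)=\infty$.  By
Lemma~\ref{lem:weights}, $\cB(o)=\infty$ almost surely on this event.  The
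result follows from Theorem~\ref{thm:exact}(i).
\end{proof}

\begin{remark}
By \eqref{eq:occupation-capacity}, the same proof applies when
\eqref{eq:volume-condition} is replaced by the weaker condition
$\int_1^\infty r\Cap(B_\rho(o,r))^{-1}\dd r=\infty$.  For $\nu=\mu$,
Theorem~\ref{thm:occupation} and Lemma~\ref{lem:green-stopping} also show that
either condition forces $\sum_ng(o,X_n)=\infty$ almost surely, on an arbitrary
network.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:counting}]
Take $\nu=\mu=\deg$ and $\rho\equiv1$.  Let each vertex $x$ distribute the mass
$\mu(x)$ uniformly over $B(x,n)$.  Since $B(x,n)\subset B(o,2n)$ for
$x\in B(o,n)$, \eqref{eq:mtp} gives
\[
        \E\frac{\mu(B(o,n))}{|B(o,2n)|}
        \le\E\sum_{x\in B(o,n)}\frac{\mu(x)}{|B(x,n)|}=\E\mu(o).
\]
Hence the variables $W_n:=\mu(B(o,n))/v(2n)$ are tight.  Put
$a_n:=n^3/v(2n)$; monotonicity of $v$ gives $\sum_na_n=\infty$.

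Suppose that, for some $K$, the event $\Omega_K:=\{\sum_na_n/W_n\le K\}$ has
probability $p>0$.  Choose $R$ with $\Prob(W_n>R)\le p/2$ for all $n$.  Then
\[
        K\ge\sum_na_n\,\E\bigl[\1_{\Omega_K}W_n^{-1}\bigr]
        \ge\frac p{2R}\sum_na_n=\infty,
\]
which is impossible.  Thus $\sum_nn^3/\mu(B(o,n))=\infty$ almost surely.  This
is \eqref{eq:volume-condition}, so Theorem~\ref{thm:volume} applies.
\end{proof}

\subsection{Proof of the monotonicity principle}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
By Theorem~\ref{thm:exact}(ii), $\cB(o)=\infty$ almost surely.  Let $g'$ and
$\cB'$ be the Green kernel and Green energy on the infinite components of
$\mu'$, with $g'(x,y)=0$ for vertices in different components.  For an integer
$K\ge1$, let $A$ be the set of vertices $x$ of infinite components such that
$\cB'(x)<\infty$ and $\mu'(x)\ge1/K$.  Then
\[
        \sum_{y\in A}g'(x,y)^2\le K\cB'(x)<\infty,
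        \qquad x\in A.
\]
Apply \eqref{eq:variational} to $\mu$, and to each component of $\mu'$ that
meets $A$.  Since $\cE\ge\cE'/C$, we obtain \eqref{eq:form-comparison} with
$\widetilde g=Cg'$.  Lemma~\ref{lem:comparison} now shows that $A$ is almost
surely empty.

As $K$ is arbitrary, $\cB'=\infty$ on every infinite component.  Testing the
energy inequality with $\1_{\{o\}}$ gives $\mu'(o)\le C\mu(o)$.  Hence
Theorem~\ref{thm:exact}(i) applies to the $\mu'$-component of the root,
conditioned to be infinite.  Its wired forest is connected, and the same then
holds for all infinite components.
\end{proof}

\subsection{Proof of the volume criterion for branching walks}

\begin{proof}[Proof of Theorem~\ref{thm:branching}]
If the conditioned branching walk were not recurrent,
Lemma~\ref{lem:branching-stopping} would provide a stopping time with
\[
        \bP_o(\zeta=\infty)>0,
        \qquad
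        \sum_xu_\zeta(x)^q\mu(x)<\infty.
\]
This contradicts \eqref{eq:occupation-volume} and
\eqref{eq:branching-condition}.  A subgraph of $\Z^4$ satisfies
$\mu(B(o,r))\lesssim r^4$ for $r\ge1$, so the last assertion is the case $q=2$,
$\rho\equiv1$.
\end{proof}

\section{Stationary conductances and sharpness examples}

A translation-invariant random network on a countable abelian group, rooted at
the origin, satisfies \eqref{eq:mtp}, because $\E F(0,x)=\E F(-x,0)$.  Both
families in this section are of this kind.

\subsection{The transition on the lattice}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
The multiparameter ergodic theorem gives $\mu([-n,n]^d\cap\Z^d)=O(n^d)$ almost
surely.  A graph-distance ball in a cluster is contained in the lattice ball
of the same radius.  For $d\le4$, part (i) therefore follows from
Theorems~\ref{thm:volume} and~\ref{thm:branching}.

Let $d\ge5$, and let $g_0$ be the Green kernel of $\Z^d$ with unit
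conductances.  Orient the edges arbitrarily, write $\nabla_e$ for the
difference along $e$, and put $j_x(e):=\nabla_eg_0(x,\cdot)$.  Let $|e-x|\ge1$
be the larger of the graph distances from $x$ to the endpoints of $e$.  The
classical difference estimate \cite[Section~1.5]{Lawler91} states that
$|j_x(e)|\lesssim|e-x|^{1-d}$.  Define
\[
        \widetilde g(x,y):=\sum_e\mu_e^{-1}|j_x(e)|\,|j_y(e)|.
\]
Every $\phi\in\ell_0(\Z^d)$ satisfies $\phi(x)=\sum_ej_x(e)\nabla_e\phi$.  For
$0\le f\in\ell_0(\Z^d)$, completing the square on each edge gives
\[
        2\sum_xf(x)\phi(x)-\cE(\phi)
        \le\sum_e\mu_e^{-1}\Bigl(\sum_xf(x)j_x(e)\Bigr)^2
        \le\langle f,\widetilde gf\rangle.
\]
By \eqref{eq:variational}, $\langle f,gf\rangle\le\langle f,\widetilde
gf\rangle$.

For an integer $K\ge1$, let
\[
        A:=\Bigl\{x:\sum_{e:\,|e-x|\le r}\mu_e^{-1}\le Kr^d
        \text{ for all }r\ge1\Bigr\}.
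\]
By the ergodic theorem, almost surely $0\in A$ for some $K$.  Let $x,y\in A$
and $R:=1+|x-y|_1$.  If $|e-x|\le|e-y|$, then $|e-y|\ge R/3$.  Grouping these
edges according to the dyadic size of $|e-x|$, and treating the other edges
symmetrically, we obtain
\[
        \widetilde g(x,y)
        \lesssim K\sum_{k\ge0}2^{kd}\,2^{k(1-d)}\max\{2^k,R\}^{1-d}
        \lesssim KR^{2-d}.
\]
This is square summable in $y$ because $d\ge5$.  Lemma~\ref{lem:comparison}
gives $\cB(0)<\infty$ almost surely, and part (ii) follows from
Theorem~\ref{thm:exact}.  The proof of Theorem~\ref{thm:exact}(iii) is
deterministic, so it covers all offspring laws of finite variance at once.
\end{proof}

\subsection{Unimodular graphs with prescribed growth}

The following construction is a stationary relative of the spaces of Laakso
\cite{Laakso00} and the graphs of Barlow \cite{Barlow04}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
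For $n\ge0$, let $\Pi_n$ be the largest power of two not exceeding
$v(2^n)/(2^nv(1))$, and put $b_n:=\Pi_{n+1}/\Pi_n$.  By the hypotheses on $v$,
the $b_n$ form a bounded sequence of positive integers, and
\begin{equation}\label{eq:products}
        \Pi_n=\prod_{i<n}b_i,
        \qquad
        2^n\Pi_n\asymp v(2^n),
        \qquad
        \sum_{n\ge0}\frac{8^n}{\Pi_n}<\infty.
\end{equation}
Let $\Gamma:=\bigoplus_{n\ge0}\Z/b_n\Z$, and let $U$ be a Haar-distributed
$2$-adic integer.  Define the \emph{level} of $k\in\Z$ to be the $2$-adic
valuation of $k-U$.  Almost surely all levels are finite, and the integers of
level $n$ form one residue class modulo $2^{n+1}$.

On $V:=\Z\times\Gamma$, join $(k,\xi)$ to $(k+1,\xi)$.  Also join $(k,\xi)$ to
$(k,\xi')$ if $\xi$ and $\xi'$ differ exactly in the coordinate indexed by the
level of $k$.  Give all edges unit conductance.  The graph has bounded degree,
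and it is connected because every level occurs.  Its law is invariant under
translations of $\Z\times\Gamma$, so it is unimodular when rooted at
$o=(0,0)$.

In a ball of radius $2^n$, the first coordinate ranges over $2^{n+1}+1$
consecutive integers.  At most one of them has level greater than $n+1$.
Therefore
\[
        |B(x,2^n)|\le(2^{n+1}+1)\,\Pi_{n+2}\,\max_ib_i\lesssim v(2^n).
\]
Since $v$ is increasing and doubling, $|B(x,r)|\lesssim v(r)$ for all $r\ge1$.

We next bound the Green energy.  Let
$\mathcal Lf(x):=\sum_{y\sim x}(f(x)-f(y))$, a bounded operator on
$\ell^2(V)$.  A character of $\Gamma$ is a sequence $\chi=(\chi_n)$ of
characters of the groups $\Z/b_n\Z$, and under the Haar probability measure
its coordinates are independent and uniform.  The Fourier transform in
$\Gamma$ decomposes $\mathcal L$ into operators $\mathcal L_\chi$ on
$\ell^2(\Z)$ with quadratic forms
\[
        Q_\chi(\phi)=\sum_{k\in\Z}|\phi(k+1)-\phi(k)|^2
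        +\sum_{n:\,\chi_n\ne1}b_n\sum_{k\text{ of level }n}|\phi(k)|^2.
\]
Let $N(\chi)$ be the first index $n$ with $\chi_n\ne1$.  The set $\{N\ge n\}$
has Haar measure $1/\Pi_n$; in particular, $N$ is finite almost everywhere.

Suppose that $N(\chi)=n$.  For $k\in\Z$, let $k'$ be the integer of level $n$
in $[k,k+2^{n+1})$.  The Cauchy--Schwarz inequality gives
\[
        |\phi(k)|^2\le2^{n+1}\Bigl(|\phi(k')|^2
        +\sum_{k\le j<k'}|\phi(j+1)-\phi(j)|^2\Bigr).
\]
Each term in parentheses occurs for at most $2^{n+1}$ values of $k$.  Hence
\[
        |\phi(0)|^2\le2^{n+1}Q_\chi(\phi),
        \qquad
        \|\phi\|_2^2\le4^{n+1}Q_\chi(\phi).
\]
For $\lambda>0$, take $\phi=(\lambda+\mathcal L_\chi)^{-1}\1_{\{0\}}$.  Then
$Q_\chi(\phi)\le\phi(0)$, so the first inequality gives
$Q_\chi(\phi)\le2^{n+1}$, and the second gives $\|\phi\|_2^2\le8^{n+1}$.  By
Plancherel's theorem and \eqref{eq:products},
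\[
        \bigl\|(\lambda+\mathcal L)^{-1}\1_{\{o\}}\bigr\|_2^2
        \le\sum_{n\ge0}\frac{8^{n+1}}{\Pi_n}<\infty,
\]
uniformly in $\lambda$.  As $\lambda\downarrow0$, the resolvent
$(\lambda+\mathcal L)^{-1}\1_{\{o\}}$ increases to $g(o,\cdot)$.  Since the
degrees are bounded, $\cB(o)<\infty$.  Parts (ii) and (iii) of
Theorem~\ref{thm:exact} finish the proof.
\end{proof}

\begin{remark}
Take $v(r)\asymp r^4(\log r)(\log\log r)^\beta$ for large $r$.  If
$\beta\le1$, Corollary~\ref{cor:counting} shows that every unimodular graph
with finite expected degree and growth $O(v)$ has a connected wired forest.
If $\beta>1$, Proposition~\ref{prop:sharp} gives a unimodular graph with
bounded degree and growth $O(v)$ whose wired forest has infinitely many
components.  This threshold cannot be seen on vertex-transitive graphs, where
polynomial volume growth is always comparable to an integer power.
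\end{remark}

\end{document}
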